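\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{subsection}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{proposition}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{construction}[subsection]{Construction}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{notation}[subsection]{Notation}
\def\cB{\mathcal{B}}\def\cE{\mathcal{E}}\def\cF{\mathcal{F}}\def\cH{\mathcal{H}}
\def\cL{\mathcal{L}}\def\cN{\mathcal{N}}\def\cO{\mathcal{O}}\def\cT{\mathcal{T}}
\def\cV{\mathcal{V}}\def\cY{\mathcal{Y}}
\def\gp{\mathfrak{p}}\def\gq{\mathfrak{q}}\def\gm{\mathfrak{m}}\def\gj{\mathfrak{j}}
\def\FF{\mathbb{F}}\def\HH{\mathbb{H}}\def\PP{\mathbb{P}}\def\QQ{\mathbb{Q}}
\def\TT{\mathbb{T}}\def\ZZ{\mathbb{Z}}
\def\ba{\mathbf{a}}\def\bb{\mathbf{b}}\def\be{\mathbf{e}}\def\bk{\mathbf{k}}
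\def\bp{\mathbf{p}}\def\bq{\mathbf{q}}\def\bv{\mathbf{v}}\def\one{\mathbf{1}}
\def\ttD{\mathtt{D}}\def\ttS{\mathtt{S}}\def\rH{\mathrm{H}}
\newcommand{\Sh}{\mathrm{Sh}}\newcommand{\tor}{\mathrm{tor}}
\newcommand{\ur}{\mathrm{ur}}\newcommand{\st}{\mathrm{st}}\newcommand{\Nm}{\mathrm{N}}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Frob}{Frob}\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title[Local-global compatibility on splitting models]{Local-global compatibility at $p$ for torsion classes on splitting models of Hilbert modular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the restriction to a prime $\gp\mid p$ of the Galois representations attached to non-Eisenstein torsion classes in the coherent cohomology of Hilbert modular varieties. For every $p$, however ramified, every paritious weight and every cohomological degree, we show that each non-zero root of the mod $p$ Hecke polynomial at $\gp$ comes from an ordinary cusp form, and so gives an explicit quotient of the local residual representation. In weight one this proves residual unramifiedness when the two roots are distinct. In parallel weight one, with distinct roots and under the Taylor--Wiles hypothesis, we deduce unramifiedness modulo $p^m$. Emerton, Reduzzi and Xiao had proved this for real quadratic fields with $p$ inert.
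\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix a prime $p$ and a totally real field $F$ of degree $g>1$. We allow $p=2$, and we allow $p$ to ramify arbitrarily in $F$. Let $\cO$ be the valuation ring of a large finite extension of $\QQ_p$, with uniformizer $\varpi$ and residue field $\FF$, and put $R_m=\cO/(\varpi^m)$. Let $\Sh^\tor$ be a toroidal compactification, with boundary $\ttD$, of the Pappas--Rapoport splitting model of a Hilbert modular variety of sufficiently small level prime to $p$. The main theorem of Reduzzi and Xiao \cite{RX} attaches a Galois pseudo-representation to each Hecke eigenclass in $H^n(\Sh^\tor_{R_m},\omega^\kappa(-\ttD))$, where $\kappa=((k_\tau),w)$ is a paritious weight. It describes this pseudo-representation away from $p$ and the level. Our purpose is to describe it above $p$, as the method of Calegari and Geraghty \cite{CG} requires.

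Much is known for $n=0$. Unramifiedness in parallel weight one is proved in \cite{DW,ERX2,DDW}. For $p$ unramified, Diamond and Sasaki treat mod $p$ forms with non-zero $T_\gp$-eigenvalue \cite[Theorem 10.7.1]{DS}, and Kansal, Levin and Savitt \cite{KLS} study crystalline lifts in partial weight one. As explained in \cite[\S1.1]{KLS}, crystalline lifts of weight $\kappa$ should not be expected for all $\kappa$. For $0<n<g$, the closest result is due to Emerton, Reduzzi and Xiao \cite[Theorem 1.1]{ERX2}. They prove unramifiedness in parallel weight one when $g=2$, $p>3$ is inert, the residual image contains $\SL_2(\FF_p)$, and the residual Frobenius eigenvalues at $p$ are distinct. For $g>2$ their result is conditional on a conjecture.

Fix $\gp\mid p$, a decomposition group $G_\gp$ and a uniformizer $\varpi_\gp$. Let $\Sigma_\gp$ be the set of embeddings of $F$ inducing $\gp$. For $\tau\in\Sigma_\gp$, let $\chi_\tau:G_\gp\to\cO^\times$ be the Lubin--Tate character of $\varpi_\gp$ composed with $\tau$, and put
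\[
\mu_\tau=\mu_\tau(\kappa):=(w-1-|k_\tau-1|)/2 .
\]
This is the smaller of the two expected Hodge--Tate weights. Write $\ur(\alpha)$ for the unramified character sending arithmetic Frobenius to $\alpha$. Normalized Hecke operators $T_\gp$ and $S_\gp$ act in every weight and degree (Construction~\ref{C:T}). Modulo $\varpi$, the operator $S_\gp$ is invertible if $k_\tau=1$ for all $\tau\in\Sigma_\gp$, and is zero otherwise.

\begin{theorem}\label{T:A}
Let $\kappa$ be any paritious weight. Let $c\in H^n(\Sh^\tor_{R_m},\omega^\kappa(-\ttD))$ be a non-zero eigenclass for the tame Hecke operators and for $T_\gp,S_\gp$, and let $a_\gp,s_\gp\in\FF$ be the residual eigenvalues of the last two. Assume that the residual representation $\bar\rho$ of $c$ is absolutely irreducible. Then for every non-zero root $\alpha$ of $X^2-a_\gp X+s_\gp$:
\begin{enumerate}
\item there is a cuspidal eigenform in characteristic zero, of the same level and of regular weight, which lifts $\bar\rho$ and whose normalized $T_\gp$-eigenvalue lifts $\alpha$;
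\item the character $\ur(\alpha)\prod_{\tau\in\Sigma_\gp}\bar\chi_\tau^{\,\mu_\tau}$ is a quotient of $\bar\rho|_{G_\gp}$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{C:B}
Suppose moreover that $w=1$ and that $k_\tau=1$ for all $\tau\in\Sigma_\gp$. Then the semisimplification of $\bar\rho|_{G_\gp}$ is unramified, with Frobenius polynomial $X^2-a_\gp X+s_\gp$. If $a_\gp^2\neq4s_\gp$, then $\bar\rho$ is unramified at $\gp$.
\end{corollary}

Our proof is uniform in the tame level, so it can be combined with patching. This removes the restrictions on $g$ and on the splitting of $p$ from \cite[Theorem 1.1]{ERX2}.

\begin{theorem}\label{T:C}
Let $p>2$, and let $\TT_m$ be a local factor of the tame Hecke algebra acting on $\bigoplus_nH^n(\Sh^\tor_{R_m},\omega^{(\one,1)}(-\ttD))$, with residual representation $\bar\rho$. Assume that:
\begin{itemize}
\item $\bar\rho|_{G_{F(\zeta_p)}}$ is absolutely irreducible, and its projective image is not $\mathrm{PSL}_2(\FF_5)$ if $p=5$;
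\item for each $\gp\mid p$, the semisimplification of $\bar\rho|_{G_\gp}$ is not scalar.
\end{itemize}
Then $\bar\rho$ lifts to a representation $\rho:G_F\to\GL_2(\TT_m)$ which is unramified at all primes not dividing the level, \emph{including those above $p$}, and which satisfies $\tr\rho(\Frob_\gq)=T_\gq$ for $\gq$ prime to $p$ and to the level.
\end{theorem}

One expects unramifiedness in weight one with no hypothesis on $\bar\rho$, and we do not prove this. In particular, we do not treat reducible $\bar\rho$, and when $a_\gp^2=4s_\gp$ we show only that inertia at $\gp$ acts unipotently (see Remark~\ref{R:limit}).

Here are the main ideas. Congruences made with partial Hasse invariants do not in general respect $T_\gp$. We use instead the rank two bundles $\cH_\tau$ of \cite{RX}. Each has two filtrations, both functorial for isogenies, and the partial Hasse invariant measures their relative position. Comparing them gives exact sequences between the $T_\gp$-ordinary cohomology groups of different weights. A $\PP^1$-fibration gives one further relation, which lets us pass through long strings of embeddings of weight one; these are unavoidable when $\gp$ is highly ramified. The relations lead to weights whose ordinary cohomology lies in a single degree, and therefore lifts. The exceptions are the weights with $k_\tau\in\{0,2\}$ for all $\tau\in\Sigma_\gp$. Starting from weight one, they are reached only when $p-1$ divides the ramification index, for instance when $p=2$. We treat them by comparing cohomological degrees. Finally, weight one at $\gp$ is related to the other weights through the coordinate ring of $A[\gp]$.

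Several ingredients come from elsewhere. We rely on Diamond's results on Iwahori level \cite{Di1,Di2}, and we normalize $T_\gp$ as in \cite{FP,Di1}. That in regular weight $T_\gp$ is carried modulo $p$ by one component of the Hecke correspondence is a basic idea of higher Hida theory \cite{BP}. The $\PP^1$-fibrations of Goren--Oort divisors are studied in \cite{TX,Mi}. Doubling goes back to \cite{Wi,CG}, and the patching argument is that of \cite{CG,ERX2}.

Section 2 collects the geometry that we need and defines $T_\gp$. Section 3 proves the relations between weights, and Section 4 uses them to produce congruences. The three results above are deduced in Section 5.

\section{Splitting models and the Hecke operator at $\gp$}

We keep the notation of \cite{RX} where possible, and we enlarge $\cO$ when convenient.

\subsection{Setup}
Let $\Sh$ be the splitting model over $\cO$ of level $K=K^p\GL_2(\cO_{F,p})$, and put $X=\Sh_\FF$. We take $K^p$ sufficiently small, and such that the units of $\cO_F$ lying in $K$ are totally positive and congruent to $1$ modulo $p$. This holds for $\Gamma_{00}(\mathcal N)$ with $\mathcal N$ sufficiently divisible. All the bundles below then descend from the fine moduli space to $X$ \cite[\S2.3]{Di1}.

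Let $\Sigma$ be the set of $p$-adic embeddings of $F$. Those inducing a given prime, of ramification index $e$ and residue degree $f$, are labelled $\tau_j^l$ with $j\in\ZZ/f$ and $1\le l\le e$. For $\tau=\tau_j^l$ put
\[
(\tau^-,\nu_\tau)=(\tau_j^{l-1},1)\ \text{ if }l>1,\qquad(\tau^-,\nu_\tau)=(\tau_{j-1}^e,p)\ \text{ if }l=1.
\]
Let $\cF_j^{(l)}$ be the universal filtration, and let $[\pi]$ denote the action of a uniformizer at the given prime. The rank two bundle $\cH_\tau=[\pi]^{-1}\cF_j^{(l-1)}/\cF_j^{(l-1)}$ has determinant $\varepsilon_\tau$ \cite[Corollary 2.10]{RX}. It sits in an exact sequence
\begin{equation}\label{E:hodge}
0\to\omega_\tau\to\cH_\tau\to\upsilon_\tau\to0,\qquad\upsilon_\tau=\varepsilon_\tau\otimes\omega_\tau^{-1}.
\end{equation}
We write $\omega^\bk=\bigotimes\omega_\tau^{k_\tau}$, $\omega=\omega^\one$ and $\omega^\kappa=\omega^\bk\otimes\bigotimes\varepsilon_\tau^{(w-k_\tau)/2}$. Put $u=\#\FF^\times$. The polarization trivializes $\varepsilon_\tau$ up to constants, so $\varepsilon_\tau^u$ is Hecke-equivariantly trivial on $X$.

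Constructions 3.3 and 3.6 of \cite{RX} give a surjection $\cH_\tau\to\omega_{\tau^-}^{\nu_\tau}$ on $X$. Its restriction to $\omega_\tau$ is the partial Hasse invariant $h_\tau$. The zero loci $Z_\tau$ are proper smooth divisors with normal crossings \cite[Theorem 3.10]{RX}, and their complement is the ordinary locus. We put $Z_\cT=\bigcap_{\tau\in\cT}Z_\tau$.

\begin{lemma}\label{L:conj}
On $X$ there is an exact sequence
\begin{equation}\label{E:conj}
0\to\upsilon_{\tau^-}^{\nu_\tau}\to\cH_\tau\to\omega_{\tau^-}^{\nu_\tau}\to0,
\end{equation}
functorial for isogenies that respect the filtrations. Hence $\omega_\tau\cong\upsilon_{\tau^-}^{\nu_\tau}$ on $Z_\tau$, while away from $Z_\tau$ the sequences \eqref{E:hodge} and \eqref{E:conj} split each other.
\end{lemma}
\begin{proof}
If $l>1$ the surjection is $[\pi]$, and its kernel is $[\pi]^{-1}\cF_j^{(l-2)}/\cF_j^{(l-1)}=\upsilon_{\tau^-}$. If $l=1$ the surjection is $\mathrm{Ver}\circ[\pi]^{1-e}$. Frobenius embeds $([\pi]^{-1}\cF_{j-1}^{(e-1)}/\cF_{j-1}^{(e)})^{(p)}=\upsilon_{\tau^-}^p$ as a subbundle of $\cH_\tau$. On the Dieudonn\'e module at a geometric point, the composite of these two maps is $p[\pi]^{1-e}$, a unit times $[\pi]$. It therefore lands in $\cF_{j-1}^{(e-1)}$, and so is zero in $\omega_{\tau^-}^p$. This suffices because $X$ is reduced.
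\end{proof}

\subsection{Ample weights}\label{S:ample}
Put $\bp_\tau=\nu_\tau\be_{\tau^-}-\be_\tau$ and $\bq_\tau=\nu_\tau\be_{\tau^-}+\be_\tau$. Thus $\omega^{\bp_\tau}=\cO_X(Z_\tau)$, and $\omega^{u\bq_\tau}$ is canonically trivial on $Z_\tau$. For any $\cT$, the vectors $\bp_\tau$ $(\tau\notin\cT)$ and $\bq_\tau$ $(\tau\in\cT)$ form a basis of $\QQ^\Sigma$, since the block of each prime has determinant $\pm p^f\pm1$.

Let $\jmath:\Sh\to\Sh^*$ be the minimal compactification, and put $X^*=\Sh^*_\FF$. By \cite[Lemma 4.5]{RX}, the weight $\ba$ with $a_{\tau_j^l}=N+2(l-e-1)$ is ample on $X^*$ for large even $N$. We may assume that
\begin{equation}\label{E:ample}
0<a_{\tau^-}<\nu_\tau a_\tau\quad\text{for all }\tau.
\end{equation}
After scaling, we may also assume that $\ba$ is a positive integral combination of the $\bp_\tau$.

Every geometric component of every $Z_\cT$ meets $Z_\Sigma$. Indeed, if a component meets no $Z_\tau$ with $\tau\notin\cT$, then $\omega^\ba$ is torsion on its closure in $X^*$. So it is a point, and $\cT=\Sigma$.

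\subsection{Non-Eisenstein cohomology}
Let $\ttS$ be the set of primes dividing $p$ or the level. For $\gq\notin\ttS$, let $T_\gq$ be $\Nm\gq^{-1}$ times the sum of the pull-backs along the isogenies $A\to A/C$ with $C\cong\cO_F/\gq$, as in \cite{RX}. Let $S_\gq$ be $\Nm\gq^{-1}$ times the pull-back along $A\to A/A[\gq]$. Let $\TT$ be the $\cO$-algebra that they generate. In Sections 2--4 we may adjoin to $\TT$ any further commuting prime-to-$p$ Hecke operators.

Fix an absolutely irreducible $\bar\rho:G_{F,\ttS}\to\GL_2(\FF)$. Let $\gm$ be a maximal ideal of $\TT$ modulo which $X^2-T_\gq X+S_\gq$ is the characteristic polynomial of $\bar\rho(\Frob_\gq)$ for all $\gq\notin\ttS$. For a sheaf $\cV$ on $\Sh$ put $\rH^n(\cV)=H^n(\Sh^*,\jmath_*\cV)$. For $R=\cO$ or $R_m$ we have the standard identifications
\begin{equation}\label{E:boundary}
H^n(\Sh_R^\tor,\omega^\kappa(-\ttD))_\gm=H^n(\Sh_R^\tor,\omega^\kappa)_\gm=\rH^n(\omega_R^\kappa)_\gm .
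\end{equation}
To recall why: the higher direct images of $\omega^\kappa_R(-\ttD)$ on $\Sh^*$ vanish, and the direct image of $\omega_R^\kappa$ is $\jmath_*\omega_R^\kappa$ \cite[\S4.4]{La}. So the three groups differ by subquotients of $H^\bullet(\ttD_R,\omega^\kappa)$. For $R=\FF$ this is a sum, over the cusps, of cohomology groups of groups of units. On it $T_\gq=2$ and $S_\gq=1$ for all $\gq$ trivial in a suitable ray class group. Its localization at $\gm$ vanishes, since otherwise $\bar\rho$ would have abelian image. The general case follows by d\'evissage.

\subsection{Iwahori level}\label{S:Iw}
From now on $e$ and $f$ refer to $\gp$. Put $d=ef$, $q=p^f$ and $\Sigma^\gp=\Sigma-\Sigma_\gp$. We identify $\Sigma_\gp$ with $\ZZ/d$ so that $i^-=i-1$; note that $\prod_i\nu_i=q$. We take $\varpi_\gp\in\cO_F$ totally positive and prime to the other primes above $p$.

Let $\cY$ be the splitting model of Iwahori level at $\gp$, and put $Y=\cY_\FF$. It classifies $\gp$-isogenies $\psi:A_1\to A_2$ of degree $q$ that respect the filtrations, and it has two projections $\pi_1,\pi_2$ to $\Sh$. For $i\in\Sigma_\gp$, the isogeny induces maps
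\[
x_i:\pi_2^*\omega_i\to\pi_1^*\omega_i,\qquad y_i:\pi_2^*\upsilon_i\to\pi_1^*\upsilon_i .
\]
We use the following facts from \cite{Di1,Di2}; see also \cite[\S3]{ERX2}.
\begin{itemize}
\item[(I1)] $\cY$ is flat over $\cO$, and $(\pi_1,\pi_2)$ is finite. The projections extend to the minimal compactifications and are finite near the cusps. There is an automorphism $\sigma:(A_1\to A_2)\mapsto(A_2\to A_1/A_1[\gp])$ of $\cY$.
\item[(I2)] On $Y$ the map $\psi^*:\pi_2^*\cH_i\to\pi_1^*\cH_i$ has rank one everywhere. Locally, the $x_i$ and $y_i$ define a smooth map $Y\to\prod_i\{x_iy_i=0\}$. So $Y$ is reduced, and is the union of the smooth $g$-dimensional subschemes
\[
Y_J=\{y_i=0\text{ for }i\in J,\ x_i=0\text{ for }i\notin J\},\qquad J\subseteq\Sigma_\gp.
\]
\item[(I3)] (\cite[Theorems A and C]{Di1}) Up to a torsion line bundle, the dualizing sheaf of $\cY$ is $\pi_1^*\omega\otimes\pi_2^*\omega$. The complexes $R\pi_{1*}\cO_\cY$ and $R\pi_{1*}\pi_2^*\omega$ are vector bundles in degree zero. The map $q^{-1}\tr\circ\psi^*$ on the generic fiber extends to the \emph{saving trace} $\st:\pi_{1*}\pi_2^*\omega\to\omega$. Using $\sigma$, we may exchange the roles of $\pi_1$ and $\pi_2$.
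\item[(I4)] (\cite[Theorem B]{Di1}) Each non-empty geometric fiber of $\pi_1|_{Y_J}$ is a product of copies of $\PP^1$ and of $\Spec\overline\FF_p[t]/(t^p)$.
\end{itemize}
We use the notation $\rH^n$ on $\cY$ too. By functoriality $x_i\cdot\pi_1^*h_i=x_{i-1}^{\nu_i}\cdot\pi_2^*h_i$. Hence
\begin{equation}\label{E:image}
\pi_1(Y_J)\subseteq Z_i\ \text{ if }i\in J,\ i-1\notin J;\qquad\pi_2(Y_J)\subseteq Z_i\ \text{ if }i\notin J,\ i-1\in J.
\end{equation}

\begin{construction}\label{C:T}
A \emph{$T$-sheaf} is a coherent sheaf $\cE$ on $X$ with a map $\theta:\pi_2^*\cE\to\pi_1^*\cE$, both equivariant for the prime-to-$p$ Hecke correspondences. We require $\cE$ to be locally free on the ordinary locus and Tor-independent of $\pi_1$ and $\pi_2$. Using (I1) and (I3), define
\[
T:\rH^n(\cE\otimes\omega)\xrightarrow{\theta\circ\pi_2^*}\rH^n(\pi_1^*\cE\otimes\pi_2^*\omega)=\rH^n(\cE\otimes\pi_{1*}\pi_2^*\omega)\xrightarrow{\st}\rH^n(\cE\otimes\omega).
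\]
It commutes with $\TT$. These groups are finite, because the cusps have codimension $g\ge2$. The \emph{ordinary cohomology} of $\cE$ is the direct summand
\[
\HH^n(\cE):=\rH^n(\cE\otimes\omega)_\gm[T^{-1}].
\]
It vanishes if $\theta=0$. Suppose that a short exact sequence of $T$-sheaves splits, as a sequence of sheaves, over the ordinary locus. Then it stays exact under $\jmath_*$, $\jmath_*\pi_1^*$ and $\jmath_*\pi_2^*$, so it gives a long exact sequence of $\TT[T]$-modules $\HH^n$. All the sequences of $T$-sheaves used below split in this way.

We take $\theta=\psi^*$ on $\omega_\tau$, $\upsilon_\tau$ and $\cH_\tau$, and on $\varepsilon_\tau$ for $\tau\in\Sigma^\gp$. On $\varepsilon_i$ with $i\in\Sigma_\gp$ we take the isomorphism $\theta=i(\varpi_\gp)^{-1}\psi^*$. The trivializations of the $\varepsilon_\tau^u$ respect $\theta$. Note that the $T$-sheaf $\omega_i\otimes\upsilon_i$ is \emph{not} $\varepsilon_i$, since on it $\theta=x_iy_i=0$. For $\bb\in\ZZ^{\Sigma_\gp}$ put
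\[
\cL(\bb)=\bigotimes_{b_i>0}\omega_i^{b_i}\otimes\bigotimes_{b_i<0}\upsilon_i^{-b_i}.
\]
With $\bk_\gp=(k_i)_{i\in\Sigma_\gp}$, we have
\[
\omega^\kappa=\cL(\bk_\gp-\one)\otimes\cB_\kappa\otimes\omega,\qquad\cB_\kappa:=\bigotimes_{i\in\Sigma_\gp}\varepsilon_i^{\mu_i}\otimes\bigotimes_{\tau\in\Sigma^\gp}\omega_\tau^{k_\tau-1}\otimes\varepsilon_\tau^{(w-k_\tau)/2}.
\]
The resulting operator $T$ on $\rH^n(\omega_\FF^\kappa)$ is $T_\gp$.

The same formula defines $T_\gp$ over $\cO$ and $R_m$. In characteristic zero it is the usual operator times $\prod_ii(\varpi_\gp)^{-\mu_i}$. It applies equally to the subsheaves of sections without constant terms. So $T_\gp$ acts on $H^n(\Sh_R^\tor,\omega^\kappa(-\ttD))$, compatibly with the long exact sequences for change of coefficients. We let $S_\gp$ be the usual operator times $\prod_ii(\varpi_\gp)^{-2\mu_i}$. It is an automorphism times $\prod_ii(\varpi_\gp)^{|k_i-1|}$.
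\end{construction}

\section{Weight shifting in ordinary cohomology}

We fix $\kappa$, and hence $w$ and the $\mu_i$. In this section we relate the ordinary cohomology groups of the various $\cL(\bb)$ to each other and to weight one.

\begin{notation}
A \emph{coefficient sheaf of type $\cT\subseteq\Sigma^\gp$} is a sheaf $\cB=\cB_{\kappa'}|_W$. Here $\kappa'$ is a paritious weight that differs from $\kappa$ only in the $k_\tau$ with $\tau\in\Sigma^\gp$. The subscheme $W\subseteq X$ is cut out by powers $h_\tau^{c_\tau}$ $(\tau\in\cT)$, where the $c_\tau$ are positive multiples of $2u$.

By Serre--Tate theory, the complete local rings of $Y$ are completed tensor products over the primes above $p$, and the factors away from $\gp$ are those of $X$. So the $h_\tau$ with $\tau\in\Sigma^\gp$ form a regular sequence on $Y$, and $\cB$ is a $T$-sheaf. We write $\HH^n(\bb,\cB)$, or just $\HH^n(\bb)$, for $\HH^n(\cL(\bb)\otimes\cB)$.

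If $b_i\ne0$, let $\bb+_ir$ be the vector obtained from $\bb$ by increasing $|b_i|$ by $r$, keeping its sign. The \emph{class} of $\bb$ is $\sum_{j,l}|b_{\tau_j^l}|\,p^j\in\ZZ/(q-1)$. Each relation in Lemmas~\ref{L:move} and \ref{L:hop} involves vectors of a single class.
\end{notation}

\begin{lemma}\label{L:move}
Put $H^n=\HH^n(\cH_i\otimes\cL(\bb)\otimes\cB)$.
\begin{enumerate}
\item If $b_i\neq0$, then $H^n\cong\HH^n(\bb+_i1)$. If $b_i=0$, there is a long exact sequence
\[\cdots\to\HH^n(\bb+\be_i)\to H^n\to\HH^n(\bb-\be_i)\to\HH^{n+1}(\bb+\be_i)\to\cdots.\]
\item If $b_{i-1}\neq0$, then $H^n\cong\HH^n(\bb+_{i-1}\nu_i)$. If $b_{i-1}=0$, there is a long exact sequence
\[\cdots\to\HH^n(\bb-\nu_i\be_{i-1})\to H^n\to\HH^n(\bb+\nu_i\be_{i-1})\to\cdots.\]
\end{enumerate}
\end{lemma}
\begin{proof}
Tensor \eqref{E:hodge} and \eqref{E:conj} with $\cL(\bb)\otimes\cB$. Any term that contains both $\omega_k$ and $\upsilon_k$ for some $k\in\Sigma_\gp$ has $\theta=0$.
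\end{proof}

Call $\bb$ \emph{minimal} if $|b_i|=1$ for all $i$. Call it \emph{large} if it has no zero entry and is not minimal.

\begin{corollary}\label{C:large}
For large $\bb$, the $\TT[T]$-module $\HH^n(\bb)$ depends only on the signs and the class of $\bb$.
\end{corollary}
\begin{proof}
Consider the \emph{excess} $(|b_i|-1)_i$, a non-zero vector with non-negative entries. By Lemma~\ref{L:move}, we may exchange one unit of excess at $i$ for $\nu_i$ units at $i-1$. So we may move all the excess to one fixed index. Moving a single unit once around $\ZZ/d$ then increases it by $q-1$.
\end{proof}

\begin{lemma}\label{L:hop}
If $d\ge2$ and $b_{i-1}=b_i=0$, then $\HH^n(\bb\pm\be_i)\cong\HH^n(\bb\pm\nu_i\be_{i-1})$ for either sign.
\end{lemma}
\begin{proof}
The maps $\omega_i\to\omega_{i-1}^{\nu_i}$ and $\upsilon_{i-1}^{\nu_i}\to\upsilon_i$ through $\cH_i$ are maps of $T$-sheaves. Both have cokernel $\upsilon_i|_{Z_i}$, and both stay injective on $W$. Using the Koszul resolution of $\cB$, it suffices to prove that $H^\bullet(Z_i,\cV)=0$ for every monomial $\cV$ in the $\omega_\tau$ and $\varepsilon_\tau$ in which $\omega_{i-1}$ has exponent $1$ and $\omega_i$ has exponent $0$.

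Suppose that $k-1,k\in J$. Over $Y_J$, the rank one map $\psi^*$ on $\cH_k$ kills $\upsilon_{k-1}^{\nu_k}$ and takes values in $\omega_k$. It therefore induces an isomorphism
\begin{equation}\label{E:shift}
\pi_2^*\omega_{k-1}^{\nu_k}\cong\pi_1^*\omega_k,
\end{equation}
under which $\pi_2^*h_k$ becomes $x_k$. Take first $J=\Sigma_\gp$. By \eqref{E:shift} and the ampleness of $\omega^\ba$, a curve in $Y_{\Sigma_\gp}$ contracted by one projection is contracted by both. So both projections are finite on $Y_{\Sigma_\gp}$. The map $\pi_2:Y_{\Sigma_\gp}\to X$ is an isomorphism over the ordinary locus, hence is an isomorphism.

Now take $J=\Sigma_\gp-\{i\}$. Let $D_k\subset Y_J$ be the divisor of $x_k$ for $k\ne i$, and let $D_i$ be that of $y_i$. By \eqref{E:image} we have $\pi_1:Y_J\to Z_{i+1}$ and $\pi_2:Y_J\to Z_i$. By the previous paragraph, $\pi_2$ maps $D_i=Y_J\cap Y_{\Sigma_\gp}$ isomorphically onto $Z_i$. So $H^\bullet(Z_i,\cV)$ is a direct summand of $H^\bullet(Y_J,\pi_2^*\cV)$.

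Let $\Gamma$ be a non-empty reduced geometric fiber of $\pi_1|_{Y_J}$. It has positive dimension. Let $\lambda$ be the numerical class of $\pi_2^*\omega_{i-1}$ on $\Gamma$. By Lemma~\ref{L:conj} and \eqref{E:shift}, we have $\pi_2^*\omega_i\equiv-\nu_i\lambda$, and $\pi_2^*\omega_\tau\equiv0$ for $\tau\ne i-1,i$. Hence
\[
D_{i-1}\equiv-\lambda,\qquad D_i\equiv-\nu_i\lambda,\qquad D_k\equiv0\ \text{ otherwise}.
\]
As $\pi_2|_\Gamma$ is finite, one of $\pm\lambda$ is ample. As $D_i\cap\Gamma$ is finite, $\Gamma$ is then a curve. So $\pi_1:Y_J\to Z_{i+1}$ is flat, and by (I4) its fibers are products of $\PP^1$ with an Artinian scheme. The canonical class of $Y_J$ therefore has degree $-2$ on $\Gamma$. By (I2) and (I3), this class is
\[
\pi_1^*\omega+\pi_2^*\omega-\textstyle\sum_kD_k\equiv(1-\nu_i)\lambda+(1+\nu_i)\lambda=2\lambda .
\]
Thus $\pi_2^*\cV\equiv\lambda$ has degree $-1$ on $\Gamma$, and $R\pi_{1*}(\pi_2^*\cV|_{Y_J})=0$.
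\end{proof}

When $\bk_\gp=\one$, we need to see both roots of the Hecke polynomial. For a module $M$ with operators $T_\gp$ and $S_\gp$, let $M[U]=M\oplus UM$ be the module obtained by adjoining a root $U$ of $X^2-T_\gp X+S_\gp$.

\begin{proposition}\label{P:double}
Suppose that $\bk_\gp=\one$, and put $M=\rH^n(\omega_\FF^\kappa)_\gm$. Then $M[U]$ has a $\TT[U]$-stable filtration with at most $2^f$ graded pieces. Each is a subquotient of some $\HH^n(\bb,\cB_\kappa)$, with $\bb\neq0$ of class $0$ and with $U$ acting as $T$.
\end{proposition}
\begin{proof}
Let $\cE_j$ be the summand of the augmentation ideal of $\cO_{A[\gp]}$ on which $(\cO_F/\gp)^\times$ acts by the Teichm\"uller lift of the $j$th embedding. It is a vector bundle on $\Sh$, and we give it $\theta=\psi^*$. Put $\cE=\bigotimes_j\cE_j^{\otimes(p-1)}$.

The image $G$ of $A_1[\gp]$ in $A_2$ is a Raynaud group scheme over $\cY$ \cite{Ra}. The corresponding summands $\cN_j$ of its augmentation ideal are line bundles. Multiplication gives maps $\cN_{j-1}^p\to\cN_j$, and the sum of their cokernels is $\omega_G$. The map $\theta$ factors as
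\[
\pi_2^*\cE_j\twoheadrightarrow\cN_j\hookrightarrow\pi_1^*\cE_j,
\]
so it has rank one at every point.

\emph{Step 1: a filtration of $\cE_\FF$.} Let $i=\tau_j^e$. On $X$, the cotangent map gives a surjection $\cE_j\to\omega_{A[\gp],j}\to\omega_i$. The additive functions $\mathrm{Hom}(A[\gp],\mathbb G_a)=H^1(A,\cO_A)[\gp]$ give a subbundle $\upsilon_i\subset\cE_j$. Over the ordinary locus, let $A[\gp]^\circ$ be the identity component, which is of multiplicative type. There $\omega_i$ is the $j$-part of the augmentation ideal of $A[\gp]^\circ$, and $\upsilon_i$ consists of the $A[\gp]^\circ$-invariant functions in $\cE_j$. Both are direct summands, and the composite $\upsilon_i\to\omega_i$ is zero. By density it is zero on all of $X$.

So $\cE_j$ has a three-step filtration by $T$-sheaves, split over the ordinary locus, with outer pieces $\upsilon_i$ and $\omega_i$. At each generic point of $Y$ one of $x_i,y_i$ is non-zero, while $\theta$ has rank one. Hence $\theta=0$ on the middle piece. It follows that the only graded pieces of $\cE_\FF$ with $\theta\ne0$ are the $2^f$ sheaves $\cL(\bb)$ with $\bb=\sum_j\pm(p-1)\be_{\tau_j^e}$. These have class $0$. It remains to embed $M[U]$ in $\HH^n(\cE\otimes\cB_\kappa)$.

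\emph{Step 2: the operator $U$.} We work over $\cO$. Put $\cV=\omega^\kappa$ and $\cN=\bigotimes_j\cN_j^{p-1}$. The group $G$ is the $p$-primary kernel of $\xi=\varpi_\gp\psi^{-1}$. Consider the product $\cN\to\cO_\cY$ of the multiplication maps, and the map $\xi^*:\pi_1^*\omega\otimes\pi_2^*\omega^{-1}\to\cO_\cY$. Both are injective, with image the Fitting ideal of $\omega_G$. This identifies $\cN\otimes\pi_2^*\cV$ with $\pi_1^*\cV$.

The operator $T$ on $\rH^n(\cE\otimes\cV_\FF)$ therefore factors through $C=\rH^n(\pi_1^*\cV_\FF)$. Let $U\in\End(C)$ be the composite of the two factors in the opposite order. Then $C_\gm[U^{-1}]\cong\HH^n(\cE\otimes\cB_\kappa)$, with $U$ corresponding to $T$. By (I3), $U$ is induced by a map of vector bundles on $\Sh$,
\[
\pi_{1*}\pi_1^*\cV\to\cE\otimes\cV\to\pi_{2*}\pi_1^*\cV,
\]
which we may compute on the generic fiber. For consecutive isogenies $A_0\to A_1\to A_2$ there, with groups $G_0\subset A_1$ and $G_1\subset A_2$, the map $G_0\to G_1$ is zero if $A_2=A_0/A_0[\gp]$. Otherwise it is an isomorphism, and so respects the maps $\cN\to\cO_\cY$. Hence
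\[
U=q^{-1}\psi^*\circ(\pi_2^*\tr_{\pi_1}-\sigma^*),
\]
where $\psi^*:\pi_2^*\cV\to\pi_1^*\cV$ is normalized by using $\theta$ on $\cB_\kappa$.

\emph{Step 3: doubling.} Put $\iota_1=\pi_1^*$ and $\iota_2=\psi^*\pi_2^*$. The last formula gives
\[
U\iota_1=\iota_2,\qquad U\psi^*=\iota_2\circ\st-q^{-1}\psi^*\sigma^*\psi^* .
\]
These are identities between maps of vector bundles from $\cV$, respectively $\pi_{1*}\pi_2^*\cV$, to $\pi_{2*}\pi_1^*\cV$. So they hold integrally and modulo $\varpi$. Composing the second with $\pi_2^*$ gives $U\iota_2=\iota_2T_\gp-\iota_1S_\gp$. Thus $(\iota_1,\iota_2):M[U]\to C_\gm$ is $U$-equivariant.

The maps $t_1=\tr_{\pi_1}$ and $t_2=\tr_{\pi_2}\circ(\psi^*)^{-1}$ are integral by (I3). They satisfy $t_1\iota_1=t_2\iota_2=q+1$ and $t_1\iota_2=qT_\gp$. Since $q=0$ in $\FF$, the map $(\iota_1,\iota_2)$ is injective. Finally, $U$ is invertible on $M[U]$ because $S_\gp$ is.
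\end{proof}

\section{Congruences with ordinary cusp forms}

We now show that the groups $\HH^n(\bb,\cB)$ are built from ordinary forms in characteristic zero, in a number of steps that does not depend on the level.

\begin{notation}
An \emph{ordinary lattice} is a finite direct sum of $\cO$-torsion-free modules, each of which is the $T_\gp$-ordinary part of some $H^n(\Sh^\tor,\omega^{\kappa'}(-\ttD))_\gm$. We require that $\kappa'=(\bk',w)$ satisfy $k'_\tau\ne1$ for all $\tau\in\Sigma$, and $\mu_i(\kappa')\equiv\mu_i\pmod u$ for all $i\in\Sigma_\gp$.

A $\TT[T]$-module is \emph{liftable} if it is a subquotient of $L/\varpi L$ for an ordinary lattice $L$. Let $\ell(H)\le\infty$ be the least length of a filtration of $H$ with liftable graded pieces. This number is subadditive in exact sequences and does not increase on passing to subquotients. Below, \emph{bounded} means bounded by a constant that depends only on $g$.
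\end{notation}

\begin{theorem}\label{T:lift}
Let $\bb\ne0$ have the same class as $\bk_\gp-\one$. Then $\ell(\HH^n(\bb,\cB))$ is bounded, for every $n$ and every coefficient sheaf $\cB$.
\end{theorem}

The minimal vectors require two lemmas. Write $\ba=\ba_\gp+\ba^\gp$ according to $\Sigma=\Sigma_\gp\sqcup\Sigma^\gp$.

\begin{lemma}\label{L:high}
Let $\cT\subseteq\Sigma$, and let $\cV$ be a line bundle on $Z_\cT$. For $N\gg0$ we have $\rH^n(\cV\otimes\omega^{N\ba^\gp})=0$ for all $n>\#(\Sigma_\gp-\cT)$.
\end{lemma}
\begin{proof}
First, $\omega^{\ba^\gp}$ is nef on $X^*$. It is an effective sum of the $Z_\tau$, so we need only consider curves contained in $X$. Let $\Phi:X\to X$ be the partial Frobenius, which divides $A$ by the prime-to-$\gp$ part of the kernel of Frobenius. It is finite, and $(\Phi^r)^*\omega^\ba\cong\omega^{\ba_\gp+p^r\ba^\gp}$. This bundle has positive degree on every complete curve, and we let $r\to\infty$.

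Now use induction on $\#(\Sigma_\gp-\cT)$. For $i\in\Sigma_\gp-\cT$ and $N\gg0$, multiplication by $h_i$ is an isomorphism in the stated degrees, by the induction hypothesis. So we may twist $\cV$ by any fixed positive power of $\omega^{\ba_\gp}$. The result then follows from Fujita's theorem \cite{Fu}: after twisting a coherent sheaf by a large power of an ample bundle, its higher cohomology vanishes for every further nef twist.
\end{proof}

\begin{lemma}\label{L:eis}
If $\cB$ has type $\Sigma^\gp$, then $\HH^0(-\one,\cB)=0$.
\end{lemma}
\begin{proof}
We use a monodromy argument in the manner of Chai \cite{Ch}, on the fine moduli space over $\overline\FF_p$. Put $Z=Z_{\Sigma^\gp}$, and let $\gq\notin\ttS$ be a prime with $F_\gq=\QQ_l$.

On a component of $Z$, the geometric monodromy group of the $\gq$-adic Tate module has semisimple Zariski closure \cite[1.3.9, 3.4.1]{De}. It is therefore finite or open in $\SL_2(\ZZ_l)$. Suppose it were finite. Then, on a finite cover, all points over a given finite field would have the same trace of Frobenius in $\cO_F$. But this trace is a $\gp$-adic unit where all the $h_i$ $(i\in\Sigma_\gp)$ are non-zero, and is not a unit on $Z_\Sigma$. By \S\ref{S:ample} both kinds of points occur. So the monodromy is open.

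The group $\SL_2(F_\gq)$ preserves each connected component of the $\gq$-power level tower over $X$. By openness, the preimage of $Z$ in such a component has finitely many components. The sheaf $\cV=\cL(-\one)\otimes\cB\otimes\omega$ is an iterated extension of torsion line bundles on $Z$. Also, functions on the covers of $Z$ in this tower are locally constant, by properness or by the Koecher principle. So the sections of $\cV$ over a component of the tower form a finite-dimensional smooth representation of $\SL_2(F_\gq)$, which must be trivial. Hence $\Nm\gq\cdot T_\gq^2=(1+\Nm\gq)^2S_\gq$ on $\rH^0(\cV)$.

If $\rH^0(\cV)_\gm\ne0$, Chebotarev's theorem gives $(\tr\bar\rho)^2=4\det\bar\rho$ on $G_{F(\zeta_p)}$. The projective image of this normal subgroup is then a $p$-group, so it is trivial by irreducibility. But then $\bar\rho$ has cyclic projective image, a contradiction.
\end{proof}

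\begin{proof}[Proof of Theorem~\ref{T:lift}]
We use descending induction on the type $\cT$ of $\cB$. Say that a vector $\bb$ of the given class is \emph{good} if the theorem holds for it, for all $\cB$ of type $\cT$. Each step below uses a bounded number of exact sequences.

\emph{Step 1: changing $\cB$.} Let $\bv\in\ZZ^{\Sigma^\gp}$, and let $N$ be sufficiently divisible. We claim that, in each degree, replacing $\cB$ by $\cB\otimes\omega^{N\bv}$ changes $\ell(\HH^n(\bb,\cB))$ by a bounded amount. By \S\ref{S:ample} it suffices to treat $\bv=\bp_\tau$ for $\tau\in\Sigma^\gp-\cT$, and $\bv=\bq_\tau$ for $\tau\in\cT$.

In the first case, $h_\tau^N$ is an injection of $T$-sheaves whose cokernel is a coefficient sheaf of type $\cT\cup\{\tau\}$, and we apply the induction hypothesis. In the second case, the $p^r$th powers of local lifts of the trivialization of $\omega^{u\bq_\tau}|_{Z_\tau}$ glue over $W$ once $p^r\ge c_\tau$, as in \cite{ERX1,RX}. By functoriality they give an isomorphism of $T$-sheaves.

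\emph{Step 2: large vectors with spaced signs.} Call $I\subseteq\ZZ/d$ \emph{spaced} if $I\cap(I+1)=\emptyset$. Let $\bb$ be large. Suppose, for a sign $\eta=\pm1$, that $I=\{i:\eta b_i<0\}$ is spaced. By \eqref{E:ample}, we may choose rational numbers $\lambda_i$ with $a_i/\nu_{i+1}<\lambda_i<a_{i+1}$. Put
\[
\ba'=\ba-\sum_{i\in I}\lambda_i\bq_{i+1}.
\]
Then $\ba'$ is negative on $I$ and positive elsewhere. On $Z_{I+1}$ it is numerically equivalent to $\ba$, hence ample.

By Corollary~\ref{C:large} and Step 1, we may assume that $|b_i|=|k_i-1|+N|a_i'|$ and replace $\cB$ by $\cB\otimes\omega^{\eta N\ba^\gp}$, with $N$ large and divisible. The Koszul complex of $W$ then resolves $\cL(\bb)\otimes\cB\otimes\omega$ by sums of line bundles $\cV=\omega_\FF^{\kappa'}$, compatibly with $\theta$. Each $\kappa'$ is as in the definition of an ordinary lattice, and $\bk'-\eta N\ba'$ lies in a finite set independent of $N$. We claim that $\rH^n(\cV)_\gm[T^{-1}]$ vanishes unless $n=|I|$ (if $\eta=1$) or $n=g-|I|$ (if $\eta=-1$).

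For $I=\emptyset$ and $\eta=1$, this is Serre vanishing on $X^*$. For $I=\emptyset$ and $\eta=-1$, it follows from the same vanishing for cuspidal sheaves, Serre duality on $\Sh_\FF^\tor$, and \eqref{E:boundary}.

Suppose that $I\ne\emptyset$, and let $J=\{i:b_i>0\}$. The map $\theta$ is a multiple of $\prod_{i\in J}x_i\prod_{i\notin J}y_i$, so it kills the ideal of $Y_J$. Hence $T$ factors through $H^n(Y_J,\pi_2^*\cV)$. If $\eta=-1$, then $\pi_2(Y_J)\subseteq Z_{I+1}$ by \eqref{E:image}. So $T$ factors through restriction to $H^n(Z_{I+1},\cV)$. If $\eta=1$, then $\pi_1(Y_J)\subseteq Z_{I+1}$. By duality for the closed immersion $Z_{I+1}\subset X$, the operator $T$ then factors through the Gysin map from
\[
H^{n-|I|}(Z_{I+1},\cV\otimes\det N_{Z_{I+1}/X}).
\]
In both cases, the claim follows from Serre vanishing and duality on the smooth projective variety $Z_{I+1}$.

By the claim, the ordinary part of $H^\bullet(\Sh^\tor,\omega^{\kappa'}(-\ttD))_\gm$ lies in one degree, is torsion-free, and reduces to that of $\cV$. This degree is the same for all terms of the Koszul complex. So each $\HH^n(\bb,\cB)$ is a cohomology group of a complex of liftable modules, and $\bb$ is good.

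\emph{Step 3: all large vectors.} By symmetry, consider those with at most $d/2$ negative entries, and use induction on the number of such entries. Any subset of size at most $d/2$ can be made spaced by adjacent transpositions. For $d\le2$ it is already spaced. So assume $d\ge3$, and let us exchange opposite signs at $i-1$ and $i$.

Take $\bb'$ with $b'_{i-1}=b'_i=0$, whose other entries have the prescribed signs and absolute value at least $p+2$, and such that $\bb'+\be_i$ has the given class. Lemma~\ref{L:move} for $\cH_{i-1}$ puts $\HH^\bullet(\bb'+\be_i)$ in a long exact sequence with two large vectors. Their signs at $(i-1,i)$ are $(+,+)$ and $(-,+)$. Lemma~\ref{L:move} for $\cH_{i+1}$ does the same for $\HH^\bullet(\bb'+\nu_i\be_{i-1})$, with signs $(+,+)$ and $(+,-)$. These two groups are isomorphic by Lemma~\ref{L:hop}, and the pattern $(+,+)$ is good by induction. By Corollary~\ref{C:large}, the pattern $(-,+)$ is good if and only if $(+,-)$ is.

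\emph{Step 4: minimal vectors.} Suppose that these have the given class. Let $\bb'$ have $b_i'=0$ and all other entries $\pm1$. We claim that $\HH^\bullet(\cH_i\otimes\cL(\bb')\otimes\cB)$ has bounded $\ell$. For $d=1$ this follows from Lemma~\ref{L:move}(2) and Step 3. For $d\ge2$ the group is $\HH^\bullet(\bb'+_{i-1}\nu_i)$. Move all the excess down from $i-1$ to $i+1$, where it becomes $q/\nu_{i+1}$. Lemma~\ref{L:move} for $\cH_{i+1}$ then gives a long exact sequence with two vectors whose entries at $i$ and $i+1$ have absolute values $\nu_{i+1}$ and $q/\nu_{i+1}$. These vectors are large because $q>1$. This proves the claim.

By Lemma~\ref{L:move}(1), $\ell(\HH^n(\bb'+\be_i))$ and $\ell(\HH^{n-1}(\bb'-\be_i))$ now differ by a bounded amount. So it suffices to bound $\ell(\HH^n(\one))$, and this differs by a bounded amount from $\ell(\HH^{n-d}(-\one))$. There are three cases.
\begin{itemize}
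\item If $n<d$, the latter group is zero.
\item If $n>d$, use Step 1 with $\bv=\ba^\gp$. Then $\HH^n(\one)=0$ by Lemma~\ref{L:high}.
\item If $n=d$, we must bound $\ell(\HH^0(-\one))$. For $\cT=\Sigma^\gp$ use Lemma~\ref{L:eis}. Otherwise pick $\tau\in\Sigma^\gp-\cT$ and use Step 1 with $\bv=-\bp_\tau$. The scheme $W$ is Cohen--Macaulay, and $Z_\tau$ meets each of its components. So for $N\gg0$ no non-zero section is divisible by $h_\tau^N$, and $\HH^0$ vanishes.
\end{itemize}

\emph{Step 5: vectors with zero entries.} Use induction on the number of zeros. Suppose first that some $|b_i|\ge2$. By Lemma~\ref{L:move}, we can move excess downwards until $|b_i|\ge2$ and $b_{i-1}=0$. The same lemma then gives a long exact sequence with two vectors that have fewer zeros.

Otherwise all entries are $0$ or $\pm1$. As $\bb\ne0$, there is an $i$ with $b_i=\pm1$ and $b_{i-1}=0$. Lemma~\ref{L:hop} moves this entry to $i-1$ and multiplies it by $\nu_i$. A move with $\nu_i=1$ decreases the sum of the superscripts $l$ of the embeddings $\tau_j^l$ in the support of $\bb$. So after finitely many moves we have $\nu_i=p$, and we are in the previous case.
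\end{proof}

\begin{remark}
Step 1 uses only that the $\bp_\tau$ and $\bq_\tau$ span. We have avoided the favorable resolutions of \cite[\S4]{RX}, because the positivity asserted in \cite[Lemma 4.4]{RX} can fail. If $g=3$ and $p\cO_F=\gp^3$, the linear form $k_3-k_1-k_2$ is non-negative on $\bp_1,\bp_2,\bq_3$ and negative on $\one$.
\end{remark}

\section{Application to Galois representations}

We first read off the residual statements from Theorem~\ref{T:lift}. We then use its uniformity to pass to $R_m$.

\subsection{Ordinary lattices}\label{S:char0}
Let $L$ be an ordinary lattice of a single weight $\kappa'$. By \eqref{E:boundary}, $L[1/p]$ lies in interior cohomology. By \cite{Ha}, its eigensystems are those of cuspidal Hilbert eigenforms of level $K$ and weights $|k_\tau'-1|+1\ge2$, and the spherical operators act semisimply. The Galois representation of such a form is crystalline at $\gp$, with Hodge--Tate weights $\mu_i(\kappa')<w-1-\mu_i(\kappa')$. Its crystalline Frobenius polynomial is the unnormalized Hecke polynomial \cite{Sk}. Since $T_\gp$ is a unit, weak admissibility shows that its restriction to $G_\gp$ has the quotient
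\begin{equation}\label{E:quot}
\ur(\tilde\alpha)\prod_i\chi_i^{\mu_i(\kappa')},
\end{equation}
where $\tilde\alpha$ is the unit root of $X^2-T_\gp X+S_\gp$. This root has the same reduction as the eigenvalue of $T_\gp$.

\begin{proof}[Proof of Theorem~\ref{T:A}]
By d\'evissage in $m$, the residual eigensystem of $c$ occurs in $M=\rH^n(\omega^\kappa_\FF)_\gm$. If $\bk_\gp\ne\one$, then $s_\gp=0$, and $\alpha=a_\gp$ is an eigenvalue of $T$ on $\HH^n(\bk_\gp-\one,\cB_\kappa)$. If $\bk_\gp=\one$, then $\alpha$ is an eigenvalue of $U$ on $M[U]$, and we apply Proposition~\ref{P:double}. In both cases, Theorem~\ref{T:lift} shows that $(\gm,T-\alpha)$ is in the support of an ordinary lattice. As the lattice is torsion-free, this gives (1). Reducing \eqref{E:quot} gives (2), since $\bar\chi_i^{\,u}=1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:B}]
Here all the $\mu_i$ are zero. As $w=1$, the operators $S_\gq$ and $S_\gp$ come from an action of a ray class group of modulus prime to $p$. So $\det\bar\rho|_{G_\gp}=\ur(s_\gp)$. Together with Theorem~\ref{T:A}, this determines the semisimplification. If the roots $\alpha,\beta$ are distinct, the two quotient maps give $\bar\rho|_{G_\gp}\cong\ur(\alpha)\oplus\ur(\beta)$.
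\end{proof}

\subsection{Taylor--Wiles levels}\label{S:TW}
Assume now the hypotheses of Theorem~\ref{T:C}, so that $\omega^\kappa=\omega$. By Theorem~\ref{T:A}, $\bar\rho$ is modular, hence odd. For a finite set $Q$ of primes, let $R_Q$ be the universal ring for deformations of $\bar\rho$ that are unramified at $p$ and outside $\ttS\cup Q$. Let $\bar R_Q$ be the quotient of $R_Q/\varpi$ on which the determinant is $\det\bar\rho$. Put $s=\#\ttS$. We recall three standard facts.

(a) There are an integer $r$ and pairwise disjoint sets $Q_N$ $(N\geq1)$, each of $r$ primes outside $\ttS$, with the following properties \cite[Proposition 3.2.5]{Ki}. For $\gq\in Q_N$, we have $\Nm\gq\equiv1\pmod{p^N}$ and $\bar\rho(\Frob_\gq)$ has distinct eigenvalues. The fixed-determinant deformation ring of $G_{F,\ttS\cup Q_N}$, framed at $\ttS$, is generated by $r+s-1-g$ elements over the completed tensor product of the local lifting rings.

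Modulo $\varpi$, the fixed-determinant lifting rings away from $p$ have dimension $3$ \cite[Theorem 2.5]{Sh}. So do the unramified ones above $p$. Hence all the rings $\bar R_{Q_N}[[z_1,\dots,z_{4s-1}]]$ are quotients of a single ring $R_\infty$, with
\[
\dim R_\infty=(r-g)+(4s-1).
\]

(b) Let $K_0(Q_N)$ be the Iwahori level at $Q_N$. Let $K_1(Q_N)$ be the kernel of the map $K_0(Q_N)\to\Delta_N=(\ZZ/p^N)^r$ given by the ratios of the diagonal entries. Let $\TT^{(N)}$ be the tame Hecke algebra with the diamond operators and the $U_\gq$ $(\gq\in Q_N)$ adjoined. Extend $\gm$ to it by choosing an eigenvalue of each $\bar\rho(\Frob_\gq)$.

The $\cO$-dual of $R\Gamma(\Sh^\tor,\omega(-\ttD))_\gm$ at level $K_1(Q_N)$ is represented by a minimal complex $C_N$ of finite free $\cO[\Delta_N]$-modules, in homological degrees $[0,g]$. Its coinvariants compute the intermediate levels. Moreover, $C_N\otimes_{\cO[\Delta_N]}\cO$ is Hecke-equivariantly isomorphic to the corresponding complex $C_0$ of level $K$. See \cite[\S7.2]{CG}, \cite[\S5]{ERX2}, and \cite[\S5]{KT} for the Iwahori--Hecke algebra argument.

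(c) On an ordinary lattice at any of these levels, $\TT^{(N)}$ acts through a reduced quotient of the universal deformation ring of $G_{F,\ttS\cup Q_N}$. Indeed, local-global compatibility at $Q_N$ puts the diamond operators and the $U_\gq$ in the image of that ring.

\begin{lemma}\label{L:TW}
Consider any level between $K_1(Q_N)$ and $K_0(Q_N)$.
\begin{enumerate}
\item The image of $\TT^{(N)}$ in $\End H^\bullet(\Sh^\tor_\FF,\omega(-\ttD))_\gm$ is a quotient of $\bar R_{Q_N}$ modulo an ideal $\gj$ with $\gj^t=0$. Here $t$ does not depend on $N$ or on the level.
\item For every $m$, the algebra $\TT^{(N)}$ acts on $H^0(\Sh^\tor_{R_m},\omega(-\ttD))_\gm$ through a quotient of $R_{Q_N}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $M$ be either module, and fix $\gp\mid p$. By Corollary~\ref{C:B}, the residual roots of $X^2-T_\gp X+S_\gp$ on $M$ are the two distinct Frobenius eigenvalues $\alpha,\beta$ of $\bar\rho$. By Hensel's lemma $M[U]=M_\alpha\oplus M_\beta$, and each summand is isomorphic to $M$ over $\TT^{(N)}$.

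Let $L_\alpha$ be the localization of an ordinary lattice at $T-\alpha$. The representation of $G_\gp$ over its Hecke algebra has a free rank one quotient interpolating \eqref{E:quot}. To see this, diagonalize a Frobenius element. The relevant off-diagonal matrix entry vanishes at every point of characteristic zero, so it vanishes. Also, a lift of $\bar\rho|_{G_\gp}$ with unramified free quotients lifting both $\ur(\alpha)$ and $\ur(\beta)$ is their direct sum, by Nakayama's lemma, and so is unramified.

(1) Proposition~\ref{P:double} and Theorem~\ref{T:lift} give a filtration of $M\cong M_\alpha$ of bounded length, with graded pieces that are subquotients of some $L_\alpha/\varpi$. There \eqref{E:quot} is unramified. Take a common refinement of these filtrations, for both roots and all $\gp$. The $S_\gq$ act through a finite group independent of $N$, since the level contains the scalars at $Q_N$. So we may refine further until they act by scalars. The annihilator $\gj$ of the associated graded module has the required properties.

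(2) This is the degree zero doubling argument of \cite[Proposition 5.3]{ERX2}, which we recall. On the ordinary locus $T_\gp=U+V$, where the two terms come from isogenies with \'etale and with multiplicative kernel, and $UV=S_\gp$. So $M[U]$ maps $U$-equivariantly to the cusp forms on the ordinary locus. This map is injective on $M_\alpha$. Otherwise some non-zero cusp form $\phi$ killed by $\varpi$ would satisfy $V\phi=\alpha\phi$. That is impossible, since the Fourier coefficients of $V^r\phi$ are supported on indices divisible by $\gp^r$.

Now multiply by the lift to $R_m$ of a product of partial Hasse invariants of weight $(N'\ba,0)$, with $N'$ large and divisible \cite[\S3.13]{RX}. This makes the image of $M_\alpha$ holomorphic, of a weight $\kappa'$ in which cusp forms lift to $\cO$ and in which $T_\gp\equiv U\pmod{\varpi^m}$. So $M_\alpha$ embeds in some $L_\alpha/\varpi^m$. The character \eqref{E:quot} is unramified modulo $\varpi^m$, because $\mu_i(\kappa')=-N'a_i/2$. The same holds for $\beta$, and the result follows.
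\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:C}]
Put $\Lambda=\cO[[\ZZ_p^r]]$ and $\Lambda_k=R_k[\Delta_k]$. Fix a non-principal ultrafilter on the indices $N$; ``almost all'' will refer to it. The terms of the $C_N$ have the same ranks as those of $C_0$. After choosing bases, the complexes $C_N\otimes\Lambda_k$ are therefore equal to a single complex $C(k)$ for almost all $N$. Put $C_\infty=\varprojlim C(k)$. This is a complex of finite free $\Lambda$-modules in degrees $[0,g]$, and $C_\infty\otimes_\Lambda\cO\cong C_0$. The ultraproduct $\TT^{(\infty)}$ of the $\TT^{(N)}$ acts on it up to homotopy.

Let $B$ be the image of $\TT^{(\infty)}$ in $\End_\Lambda H_\bullet(C_\infty/\varpi)$, a finite $\Lambda$-algebra. We have $H_\bullet(C_\infty/\varpi)=\varprojlim H_\bullet(C(k)/\varpi)$. So each finite quotient of $B$ is a quotient of the image of $\TT^{(N)}$ on $H_\bullet(C_N\otimes\Lambda_k/\varpi)$, for some $k$ and almost all $N$. Apply Lemma~\ref{L:TW}(1) to these quotients and pass to the limit by compactness. We obtain an ideal $\gj\subset B$ with $\gj^t=0$, and a surjection $R_\infty\to(B/\gj)[[z_1,\dots,z_{4s-1}]]$. Hence
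\[
\dim_{\Lambda/\varpi}H_\bullet(C_\infty/\varpi)=\dim B\le r-g .
\]
Over a regular local ring, a complex of finite free modules in degrees $[0,g]$ whose homology has codimension at least $g$ is a resolution of its $H_0$ \cite[Lemma 6.2]{CG}. This applies to $C_\infty/\varpi$. By Nakayama's lemma, $C_\infty$ is a resolution of $H_0(C_\infty)$.

An element of $\TT^{(\infty)}$ that kills $H_0(C_\infty)$ is therefore null-homotopic, and kills $H_\bullet(C_0/\varpi^m)$. Arguing with finite quotients as before, we find $k$ such that, for almost all $N$, the action of $\TT^{(N)}$ on $H_\bullet(C_0/\varpi^m)$ factors through its action on $H_0(C_N\otimes\Lambda_k)$. The latter module is dual to one of those in Lemma~\ref{L:TW}(2).

We obtain $\rho_N:G_F\to\GL_2(\TT_m)$, unramified at $p$ and outside $\ttS\cup Q_N$, with $\tr\rho_N(\Frob_\gq)=T_\gq$ for $\gq\notin\ttS\cup Q_N$. Two such representations have the same trace, so they are conjugate, $\bar\rho$ being absolutely irreducible. Since the sets $Q_N$ are disjoint, any one of them has all the required properties.
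\end{proof}

\begin{remark}\label{R:limit}
Suppose that $\alpha=\beta$ and that $\bar\rho$ is ramified at $\gp$. Doubling would give a contradiction if the ordinary relations held on $M[U]$ itself, as they do in degree zero \cite{DDW}. Theorem~\ref{T:lift} gives them only on the graded pieces of a filtration, and these do not detect the Jordan blocks of $U$. This is why Corollary~\ref{C:B} and Theorem~\ref{T:C} require distinct roots.
\end{remark}

\end{document}
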